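\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb,mathrsfs}
\usepackage{hyperref}

\title{The Donaldson geometric flow is not a global semiflow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\p}{\partial}
\newcommand{\R}{{\mathbb R}}
\newcommand{\CP}{{\mathbb C\mathrm P}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\sE}{\mathscr E}
\newcommand{\sS}{\mathscr S}
\newcommand{\sX}{\mathscr X}
\newcommand{\sY}{\mathscr Y}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\rhobar}{\bar\rho}
\newcommand{\gabar}{\bar\gamma}
\newcommand{\dvol}{\mathrm{dvol}}
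\newcommand{\osc}{\mathrm{osc}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\pt}[1]{\smallskip\noindent{\bf (#1)}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\begin{document}
\maketitle

\begin{abstract}
The Donaldson geometric flow develops singularities in finite time on every
closed symplectic four-manifold, provided that the background metric is real
analytic near one point. This includes $\CP^2$ and the hyperK\"ahler
surfaces. The initial conditions of singular solutions are $W^{1,4}$-dense in
the space of symplectic forms. We also extend Krom's local semiflow from the
Besov space $B^{1,p}_2$, $p>4$, to all continuous symplectic forms, and solve
the equation for bounded, uniformly nondegenerate forms of small mean
oscillation. For the metrics above, the absolute minimum of the energy has a
$W^{1,p}$-neighborhood of global solutions exactly when $p>4$.
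\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Fix a closed oriented four-manifold $M$ and a Riemannian metric $g$ with
volume form $\dvol$ and Hodge operator $*$. For $a\in H^2(M;\R)$ let $\sS_a$
be the space of symplectic forms in the class $a$ that induce the given
orientation. The Donaldson geometric flow is the equation
\begin{equation}\label{eq:flow}
\p_t\rho=d*^\rho d\Theta^\rho,\qquad
\Theta^\rho:=*\frac{\rho}{u}-\frac12\Bigl|\frac{\rho}{u}\Bigr|^2\rho,\qquad
u:=\frac{\rho\wedge\rho}{2\,\dvol}.
\end{equation}
Here $*^\rho$ is the Hodge operator of a metric determined by $g$ and $\rho$.
On one-forms it is characterized by
\begin{equation}\label{eq:star}
*^\rho\iota(Y)\rho=-\rho\wedge g(Y,\cdot)
\end{equation}
for all vector fields $Y$. Equation~\eqref{eq:flow} is a negative gradient
flow of the energy $\sE(\rho):=\int_M u^{-1}|\rho^+|^2\,\dvol$. If
$\om\in\sS_a$ is compatible with $g$, then it is the unique absolute minimum
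of $\sE$.

Donaldson~\cite{DON} derived the flow from a hyperK\"ahler moment map and
proposed it as an approach to the question whether $\sS_a$ is connected. The
first step of this conjectural program, as formulated by Krom and
Salamon~\cite[Remark~3.7]{KROMSAL}, is long time existence for all initial
conditions. Krom~\cite{KROM} proved that~\eqref{eq:flow} defines a smooth
local semiflow on the symplectic forms of class $B^{1,p}_2$ for $p>4$, and that
$\om$ attracts a neighborhood in this topology. Pinsard Morel~\cite{PM} gave
a proof of short time existence for the corresponding flow of diffeomorphisms
of the four-torus. It is now known that $\sS_a$ can be disconnected, by work of
Lin, Wu, Xie and Zhang~\cite{LWXZ} on irrational ruled surfaces and of Lou and
Zhang~\cite{LZ} on the four-torus. In these cases some solutions fail to
converge to $\om$. This does not decide long time existence, because they
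might approach other critical points or degenerate in infinite time.

Our main result is that long time existence fails
(Theorem~\ref{thm:singular}). The only assumption is that $g$ is real analytic
near one point. Singular solutions then start in every $W^{1,4}$-neighborhood
of every symplectic form, in its isotopy class and with almost the same
energy. The function $u$ blows up at the rate $1/(T-t)$, while $\rho^+/u$,
the quantity behind the regularity theory in~\cite{KROM}, stays bounded. We
also bring the local theory to the scale invariant level. The flow is a local
semiflow with real analytic time-$t$ maps on the continuous symplectic forms
(Theorem~\ref{thm:semiflow}), and it can be started at bounded, uniformly
nondegenerate forms of small mean oscillation (Theorem~\ref{thm:rough}).
Together these results determine the exact range of Sobolev exponents for
which $\om$ is stable (Corollary~\ref{cor:sharp}).

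The following example is the motivation for the construction. On the flat
torus $T^2\times T^2$ with coordinates $(x,\theta)$ consider the forms
$dy_1\wedge d\theta_1+dy_2\wedge d\theta_2$, where $x\mapsto y$ is a
diffeomorphism of $T^2$. The flow reduces to the linear heat equation for the
inverse map $y\mapsto x$, and the heat equation need not keep a Jacobian
positive. Without symmetry the equation stops being uniformly parabolic as the
Jacobian tends to zero, and its first order terms lose derivatives. We make up
for the loss with analytic norms along a circle, whose radius of analyticity
shrinks to zero at the same rate as the Jacobian.

Section~\ref{sec:poisson} rewrites the flow in terms of the Poisson bracket.
Sections~\ref{sec:existence} and~\ref{sec:semiflow} contain the local theory.
They use DeTurck's trick~\cite{DET} and scale invariant norms in the spirit of
Koch and Tataru~\cite{KT} and Koch and Lamm~\cite{KL1,KL2}; see
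also~\cite{CHN} for quasilinear systems with continuous initial data.
Section~\ref{sec:singular} constructs the singular solutions. The exponential
Fourier weights used there are those of Foias and Temam~\cite{FT}, and the
shrinking radius is familiar from the abstract Cauchy--Kovalevskaya
theorem~\cite{NIR}. The appendix collects the product estimates for these
weights.

\medskip\noindent{\bf Notation and Conventions.}
Repeated indices are summed, $\nabla$ is the Levi-Civita connection of $g$,
$\Delta=dd^*+d^*d$, and $\dvol_\rho:=u\,\dvol$. The letter $c$ denotes
positive constants that may change from line to line. For $\kappa\ge1$ put
$$
\cK_\kappa:=\{\rho\in\Lambda^2T^*M\,:\,|\rho|\le\kappa,\ u\ge1/\kappa\}.
$$
Fix $r_0\le1$ below the injectivity radius. For $0<r\le r_0$ define
$$
\osc_r(\rho):=\sup_{x\in M,\,0<s\le r}\ \inf_{\tau\in\Lambda^2T_x^*M}\
\frac1{\mathrm{Vol}(B_s(x))}\int_{B_s(x)}|\rho-\tau|\,\dvol,
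$$
where $\tau$ is extended by radial parallel transport, and put
$\norm{\rho}_{\mathrm{BMO}}:=\norm{\rho}_{L^1}+\osc_{r_0}(\rho)$. This norm is
controlled by the $L^\infty$-norm and, by the Poincar\'e inequality, by the
$W^{1,4}$-norm. If $\rho$ is continuous or of class $W^{1,4}$, then
$\osc_r(\rho)\to0$ as $r\to0$. From parabolic theory~\cite{EID,LSU} we use
linear solvability, the local Schauder estimates (in the interior and up to
the initial time), and short time existence for quasilinear strongly parabolic
systems with smooth data.

\section{The Evolution Equation for the Poisson Bracket}\label{sec:poisson}

This section expresses the flow through the inverse $\pi$ of $\rho$. In local
coordinates define
\begin{gather*}
\pi^{ab}\rho_{cb}=\delta^a_c,\qquad
\{F,G\}:=\pi^{ab}\p_aF\,\p_bG,\qquad D^a:=\{x^a,\cdot\},\\
\gamma^{ab}:=g_{cd}\pi^{ca}\pi^{db},\qquad
\cP:=\p_t-\gamma^{ab}\nabla_a\nabla_b .
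\end{gather*}
The tensor $\gamma=\gamma(\rho)$ is positive definite and is a polynomial in
$\rho$ and $1/u$. Moreover $|\pi|=|\rho|/u$.

\begin{theorem}[{\bf The Poisson Bracket}]\label{thm:poisson}
\pt{i} Every symplectic form $\rho$ satisfies
$$
*^\rho d\Theta^\rho=-\iota(V)\rho=\gamma^{ab}\nabla_a\rho_{bc}\,dx^c,\qquad
V^c:=g_{bd}\pi^{ba}\nabla_a\pi^{dc}.
$$
\pt{ii} Let $\rho$ be a smooth solution of~\eqref{eq:flow} and put
$n_e:=g_{bc}\pi^{bd}\Gamma^c_{de}$ in a chart. Then all time dependent
functions $F,G$ satisfy
\begin{equation}\label{eq:bracket}
\begin{split}
\cP\{F,G\}&=\{\cP F,G\}+\{F,\cP G\}-2g_{bc}\{D^bF,D^cG\}\\
&\quad+\{g_{bc},G\}D^bD^cF+\{F,g_{bc}\}D^bD^cG\\
&\quad+\{n_e,G\}D^eF+\{F,n_e\}D^eG .
\end{split}
\end{equation}
\end{theorem}

\begin{proof}
We prove (i). Define $V$ by $\iota(V)\rho=-*^\rho d\Theta^\rho$.
By~\eqref{eq:star} this means $d\Theta^\rho=-\rho\wedge g(V,\cdot)$. The
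differential of the energy is
$\hat\rho\mapsto\int_M\Theta^\rho\wedge\hat\rho$
by~\cite[Proposition~3.4]{KROMSAL}. If $\psi_s$ is the flow of a vector field
$Y$, it follows that
$$
\frac{d}{ds}\Big|_{s=0}\sE((\psi_s)_*\rho)
=\int_Md\Theta^\rho\wedge\iota(Y)\rho=-\int_Mg(V,Y)\,\dvol_\rho .
$$
On the other hand $2u=|\rho^+|^2-|\rho^-|^2$, and so
$$
\sE((\psi_s)_*\rho)=\mathrm{Vol}(M)+\frac12\int_M|\pi|^2_{\psi_s^*g}\,\dvol_\rho .
$$
The derivative of this expression at $s=0$ is
$\int_M\gamma^{ac}\nabla_aY_c\,\dvol_\rho$. Hence
$uV^c=\nabla_a(u\gamma^{ac})$. Hamiltonian vector fields preserve
$\dvol_\rho$, so $\nabla_a(u\pi^{ba})=0$, and the formula for $V$ follows. The
remaining equation holds because
$(\nabla_a\pi^{dc})\rho_{ce}=-\pi^{dc}\nabla_a\rho_{ce}$.

We prove (ii). Expanding $g_{bc}\pi^{bd}\nabla_d(\pi^{ca}\nabla_aF)$ in two
ways gives
$$
\cP=(\p_t+V)-g_{bc}D^bD^c-n_eD^e .
$$
By (i) the flow is $\p_t\rho+\mathcal L_V\rho=0$, so $\p_t+V$ is a derivation
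of the bracket. Each $D^b$ is a derivation of the bracket by the Jacobi
identity. Apply these rules to $\cP\{F,G\}$ and subtract
$\{\cP F,G\}+\{F,\cP G\}$. By the Leibniz rule the remainder consists of the
other terms in~\eqref{eq:bracket}.
\end{proof}

The coordinate functions satisfy
\begin{equation}\label{eq:Px}
\cP x^a=\Gamma^a:=\gamma^{bc}\Gamma^a_{bc}.
\end{equation}
Thus~\eqref{eq:bracket} with $F=x^a$ and $G=x^b$ is a parabolic system with
scalar principal part,
\begin{equation}\label{eq:pi}
\p_t\pi=\gamma^{ab}\p_a\p_b\pi+Q(x,\pi,\p\pi),
\end{equation}
where $Q$ is a polynomial in $\pi$ and $\p\pi$. Part (i) also shows that for
$q>0$ the flow is invariant under the two scalings
\begin{equation}\label{eq:scaling}
(g,\rho_t)\mapsto(qg,q\rho_{t/q}),\qquad
(g,\rho_t)\mapsto(g,q\rho_{t/q^2}).
\end{equation}

\section{Local Existence}\label{sec:existence}

In this section we solve the flow for initial conditions that need not be
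continuous. The existence time is bounded below by the square of the scale at
which the initial form is nearly constant.

\begin{theorem}[{\bf Rough Initial Conditions}]\label{thm:rough}
For all $\kappa\ge1$ and $\delta>0$ there is an $\eps>0$ such that the
following holds. Let $0<r\le r_0$, put $T:=\eps r^2$, and let $\rho_0$ be a
closed two-form of class $L^\infty$ with
\begin{equation}\label{eq:hyp}
\rho_0\in\cK_\kappa\ \text{almost everywhere},\qquad\osc_r(\rho_0)\le\eps .
\end{equation}
\pt{i} There is a smooth solution $\rho$ of~\eqref{eq:flow} on $M\times(0,T]$
in the class of $\rho_0$, with values in $\cK_{2\kappa}$, that converges to
$\rho_0$ in the sense of distributions as $t\to0$. It satisfies
$$
|\rho_t-e^{-t\Delta}\rho_0|\le\delta,\qquad
|\nabla^k\rho_t|\le c(k,\kappa)\,t^{-k/2}.
$$
\pt{ii} Let $\rho'$ be a smooth solution on $M\times(0,T')$ that converges to
$\rho_0$ in the sense of distributions, and suppose that $\rho'_s$
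satisfies~\eqref{eq:hyp} for all small $s$. Then $\rho'=\rho$ where both are
defined.

\pt{iii} Near $\rho_0$ the solution map is the restriction of a real analytic
map from closed $L^\infty$-forms to $L^\infty(M\times(0,T])$. If $\rho_0$ is
continuous, or smooth, then so is $\rho$ on $M\times[0,T]$.
\end{theorem}

The proof is on page~\pageref{proof:rough}. It rests on two lemmas.

\begin{lemma}[{\bf Heat Extension}]\label{lem:heat}
Given $\kappa$ and $\delta$, there is an $\eps\in(0,\delta]$ such
that~\eqref{eq:hyp} implies, for $\rhobar_t:=e^{-t\Delta}\rho_0$ and
$0<t\le\eps r^2$,
$$
\mathrm{dist}(\rhobar_t,\cK_\kappa)+\sum_{k=1}^3t^{k/2}|\nabla^k\rhobar_t|\le\delta .
$$
\end{lemma}

\begin{proof}
Suppose that the estimate fails at $(x_\nu,t_\nu)$ for a sequence of initial
forms with $\eps_\nu\to0$. Rescale lengths by $t_\nu^{-1/2}$ and time by
$t_\nu^{-1}$, and use normal coordinates and radially parallel frames at
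$x_\nu$. The metrics converge to the Euclidean metric. The solutions are
uniformly bounded, by the Weitzenb\"ock formula and the maximum principle.
Since $r_\nu/\sqrt{t_\nu}\to\infty$, a subsequence of the initial forms
converges in $L^1_{\rm loc}(\R^4)$ to a constant form $\tau\in\cK_\kappa$. By
interior estimates a further subsequence of the solutions converges in
$C^\infty_{\rm loc}(\R^4\times(0,\infty))$ to a bounded solution of the heat
equation with initial value $\tau$. This solution is the constant $\tau$,
which contradicts the choice of $(x_\nu,t_\nu)$.
\end{proof}

For a tensor field $h$ on $M\times(0,T]$ let $|h|_{k,t}$ be its parabolic
H\"older norm of order $k+\frac12$ on $M\times[t/2,t]$, where lengths are
measured in units of $\sqrt t$ and time in units of $t$. Thus each spatial
derivative has the weight $\sqrt t$. Define Banach spaces $\sX$ and $\sY$ by
the norms
$$
\norm{\lambda}_\sX:=\sup_{0<t\le T}t^{-1/2}|\lambda|_{2,t},\qquad
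\norm{h}_\sY:=\sup_{0<t\le T}t^{1/2}|h|_{0,t}.
$$
From now on $\delta$ is small in terms of $\kappa$, and
$\gabar:=\gamma(\rhobar)$. By Lemma~\ref{lem:heat} and the heat equation,
$\gabar$ is uniformly elliptic and
\begin{equation}\label{eq:barbounds}
|\rhobar|_{0,t}+|\gabar|_{0,t}\le c,\qquad
\norm{\nabla\rhobar}_\sY+\norm{\nabla\gabar}_\sY\le c\delta ,
\end{equation}
where $c$ depends only on $\kappa$ and $(M,g)$.

\begin{lemma}[{\bf The Linear Equation}]\label{lem:linear}
The operator $L:=\p_t-\gabar^{ab}\nabla_a\nabla_b$ on one-forms is an
isomorphism from $\sX$ to $\sY$, and $\norm{L^{-1}}\le c$.
\end{lemma}

\begin{proof}
Let $\lambda\in\sX$ and $h:=L\lambda$. Then $\lambda$ tends to zero uniformly
as $t\to0$, and $L|\lambda|^2\le2|\lambda||h|$. The maximum principle gives
$|\lambda_t|\le2\sqrt t\,\norm{h}_\sY$. The interior Schauder estimate on
cylinders of radius comparable to $\sqrt t$ now gives
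$\norm{\lambda}_\sX\le c\norm{h}_\sY$. To prove surjectivity, multiply
$h\in\sY$ by $\chi(t/s)$, where $\chi$ vanishes on $[0,1]$ and equals one on
$[2,\infty)$. Solve the resulting equation with $\lambda=0$ for $t\le s$, and
let $s\to0$, using the estimate and the Arzel\`a--Ascoli theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rough}]\label{proof:rough}
We prove (i). Write $\rho=\rhobar+d\lambda$ and $\gamma=\gamma(\rho)$. By
Theorem~\ref{thm:poisson}~(i), $\rho$ solves~\eqref{eq:flow} whenever
\begin{equation}\label{eq:gauge}
\p_t\lambda=\gamma^{ab}\nabla_a\rho_{bc}\,dx^c+d^*\rhobar
+d(\gabar^{ab}\nabla_a\lambda_b).
\end{equation}
This is the equation $L\lambda=N(\lambda)$, where
\begin{align*}
N(\lambda)_c:={}&(\gamma^{ab}-g^{ab})\nabla_a\rhobar_{bc}
+(\gamma^{ab}-\gabar^{ab})\nabla_a(d\lambda)_{bc}\\
&+(\nabla_c\gabar^{ab})\nabla_a\lambda_b
+\gabar^{ab}[\nabla_c,\nabla_a]\lambda_b .
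\end{align*}
We have $|\nabla\lambda|_{0,t}+\norm{\nabla^2\lambda}_\sY\le c\norm{\lambda}_\sX$,
and $\norm{\lambda}_\sY\le cT\norm{\lambda}_\sX$ with $T\le\delta$.
Hence~\eqref{eq:barbounds} gives $\norm{N(0)}_\sY\le c\delta$ and, for small
$\lambda,\lambda'\in\sX$,
$$
\norm{N(\lambda)-N(\lambda')}_\sY\le
c\,(\delta+\norm{\lambda}_\sX+\norm{\lambda'}_\sX)\norm{\lambda-\lambda'}_\sX .
$$
So for small $\delta$ the map $L^{-1}N$ is a contraction of a closed ball in
$\sX$ whose radius depends only on $\kappa$ and $(M,g)$. Its fixed point
satisfies $\norm{\lambda}_\sX\le c\delta$. Therefore
$|\rho-\rhobar|\le c\delta$, the form $\rho$ has values in $\cK_{2\kappa}$,
and $|\lambda_t|\le c\sqrt t$. The principal part of~\eqref{eq:gauge} is within
$c\delta$ of that of $L$, so the system is strongly parabolic. Differentiating
it and applying the interior Schauder estimates at the scale $\sqrt t$ gives
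smoothness and the bounds for $\nabla^k\rho$. Replace $\delta$ by $\delta/c$ to
obtain (i).

We prove (iii). The map $\rho_0\mapsto(\rhobar,\nabla\rhobar)$ is linear and
bounded with respect to the norms in~\eqref{eq:barbounds}, and $\gamma$ is a
polynomial in $\rho$ and $1/u$. Hence
$(\rho_0,\lambda)\mapsto L\lambda-N(\lambda)\in\sY$ is real analytic. Its
derivative in $\lambda$ is invertible at the fixed point, so the implicit
function theorem applies. If $\rho_0$ is continuous, we may apply (i) with
arbitrarily small $\delta$ after shrinking $r$. The fixed point on the shorter
interval is the restriction of $\lambda$, so $\rho_t\to\rho_0$ uniformly. If
$\rho_0$ is smooth, then~\eqref{eq:gauge} has a solution with $\lambda_0=0$
that is smooth up to $t=0$. Its $\sX$-norm over $(0,T']$ is $O(\sqrt{T'})$, so
it agrees with the fixed point for small $t$.

We prove (ii). Suppose first that $\rho'$ is smooth up to $t=0$. Put
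$$
\lambda^0_t:=\int_0^t(*^{\rho'}d\Theta^{\rho'}+d^*\rhobar)\,ds
$$
and solve the scalar equation $\p_tf=\gabar^{ab}\nabla_a(\lambda^0+df)_b$ with
$f_0=0$. Then $\lambda':=\lambda^0+df$ is a smooth solution
of~\eqref{eq:gauge} with $\lambda'_0=0$ and $\rho'=\rhobar+d\lambda'$. As
before it agrees with the fixed point for small $t$. Every smooth symplectic
form satisfies~\eqref{eq:hyp} for suitable $\kappa$ and $r$, so smooth
solutions are determined by their initial values.

In the general case it follows that $\rho'_{s+t}=\rhobar^s_t+d\lambda^s_t$ for
small $s$, where $\rhobar^s$ and $\lambda^s$ are the heat extension and the
fixed point belonging to $\rho'_s$. As $s\to0$ the forms $\rhobar^s$ converge
to $\rhobar$ in $C^\infty_{\rm loc}(M\times(0,T])$. A subsequence of
$\lambda^s$ converges locally, together with the derivatives that occur
in~\eqref{eq:gauge}, to a solution of~\eqref{eq:gauge} in the same closed ball
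of $\sX$. This limit is $\lambda$, so $\rho'=\rho$.
\end{proof}

\section{Semiflow}\label{sec:semiflow}

Let $\sS^0_a$ be the space of continuous closed two-forms in the class $a$ with
$u>0$. With the $C^0$-topology it is an open subset of an affine Banach space,
and it contains the phase spaces of~\cite{KROM}. A solution in $\sS^0_a$ is a
continuous path that is smooth and satisfies~\eqref{eq:flow} for $t>0$.

\begin{theorem}[{\bf Semiflow}]\label{thm:semiflow}
\pt{i} Every $\rho_0\in\sS^0_a$ is the initial value of a unique maximal
solution, defined on an interval $[0,T(\rho_0))$. The set
$\{(t,\rho_0):t<T(\rho_0)\}$ is open in $[0,\infty)\times\sS^0_a$. The map
$(t,\rho_0)\mapsto\rho_t$ is continuous, and it is real analytic in $\rho_0$
for each $t$.

\pt{ii} If $T(\rho_0)<\infty$, then $\rho_t$ leaves every compact subset of
$\sS^0_a$ as $t\to T(\rho_0)$.
\end{theorem}

\begin{proof}
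A compact subset of $\sS^0_a$ is equicontinuous. Hence~\eqref{eq:hyp} holds
with the same $\kappa$ and $r$ on a neighborhood of it. On this neighborhood
Theorem~\ref{thm:rough} gives existence for a uniform time $T$, uniqueness,
and a real analytic solution map into $C^0([0,T],\sS^0_a)$. This implies (ii).
To obtain (i), apply the same observation to a compact segment of an orbit and
compose finitely many solution maps.
\end{proof}

\begin{theorem}[{\bf Stability}]\label{thm:stable}
Let $\om\in\sS_a$ be compatible with $g$. For each $\kappa$ there is a
$\delta>0$ with the following property. If $\rho_0$ is a closed form in the
class $a$ with values in $\cK_\kappa$ and
$\norm{\rho_0-\om}_{\mathrm{BMO}}\le\delta$, then the solution exists for all
time and converges exponentially to $\om$ in every $C^k$-norm.
\end{theorem}

\begin{proof}
We first find an attracting ball in $\sS^0_a$, following the argument at the
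end of~\cite[Section~6]{KROM}. At $\om$ we have $u=1$, $*^\om=*$ and
$\Theta^\om=0$, and the derivative of $\Theta$ is
$\hat\rho\mapsto*\hat\rho-\hat\rho$ by~\cite[Proposition~3.3]{KROMSAL}. So the
linearized flow is $\p_t\hat\rho=-dd^*\hat\rho$. The solution map is
differentiable with values in $\sX$, and hence the differential of the
time-$t$ map at $\om$ is $e^{-t\Delta}$ on the continuous exact forms. Its norm
is at most $1/4$ for some large $t$. For this $t$ the time-$t$ map is a
contraction of a $C^0$-ball about $\om$, of radius $\delta_0$ say. Solutions
starting in this ball converge exponentially in $C^0$. By
Theorem~\ref{thm:rough}~(i) all their derivatives are bounded for $t\ge1$, so
they converge exponentially in $C^k$ by interpolation.

Now let $\eps$ be the constant of Theorem~\ref{thm:rough} for $\kappa$ and
$\delta_0/2$. Choose $r$ with $\osc_r(\om)\le\eps/2$ and put $T:=\eps r^2$. If
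$\delta\le\eps/2$, then $\rho_0$ satisfies~\eqref{eq:hyp}. Since $\om$ is
harmonic,
$$
|\rho_T-\om|\le\delta_0/2+|e^{-T\Delta}(\rho_0-\om)|
\le\delta_0/2+c(T)\norm{\rho_0-\om}_{L^1}.
$$
For small $\delta$ the right hand side is less than $\delta_0$.
\end{proof}

\section{Singularities}\label{sec:singular}

Throughout this section we assume that $g$ is real analytic in some chart
around a point $x_0\in M$. We do not assume that $g$ is compatible with a
symplectic form.

\begin{theorem}[{\bf Finite Time Singularities}]\label{thm:singular}
For every $\rho_*\in\sS_a$ there is a sequence $\rho^\nu\in\sS_a$ with the
following properties.

\pt{i} The form $\rho^\nu$ is joined to $\rho_*$ by a path in $\sS_a$ and
agrees with $\rho_*$ outside $B_{1/\nu}(x_0)$. Moreover
$\sE(\rho^\nu)\to\sE(\rho_*)$.

\pt{ii} The maximal existence time $T_\nu:=T(\rho^\nu)$ is less than $1/\nu$.
There is a constant $c_\nu$ such that the solution satisfies, for
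$0\le t<T_\nu$,
\begin{equation}\label{eq:rate}
\frac1{c_\nu(T_\nu-t)}\le\max_Mu_t\le\frac{c_\nu}{T_\nu-t},\qquad
\Bigl|\frac{\rho_t^+}{u_t}\Bigr|\le c_\nu .
\end{equation}
\pt{iii} The sequence can be chosen to converge to $\rho_*$ in $W^{1,4}$.
Alternatively, it can be chosen to have values in a fixed set $\cK_\kappa$ and
to converge to $\rho_*$ in $W^{1,p}$ for all $p<4$.
\end{theorem}

The proof is on page~\pageref{proof:singular}. Together with
Theorem~\ref{thm:stable} and the embedding $W^{1,p}\subset C^0$ for $p>4$, the
theorem has the following consequence.

\begin{corollary}[{\bf Sharp Exponents}]\label{cor:sharp}
Let $\om\in\sS_a$ be compatible with $g$. Then $\om$ has a
$W^{1,p}$-neighborhood in $\sS_a$ on which all solutions are global if and only
if $p>4$. Among the forms with values in $\cK_\kappa$, for large $\kappa$, it
has such a neighborhood if and only if $p\ge4$.
\end{corollary}

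\begin{remark}\rm
Einstein metrics are real analytic~\cite{DK}, so the theorem applies to the
Fubini--Study metric and to all hyperK\"ahler metrics. On any closed symplectic
four-manifold it applies to a $C^\infty$-dense set of compatible metrics. To
see this, replace $g$ near the origin of a Darboux chart by a Taylor polynomial
and restore compatibility by the polar decomposition. We do not know whether
the theorem holds for every smooth metric, nor whether the singularities
persist under $C^\infty$-small perturbations of the initial form.
\end{remark}

We now describe the model. Choose an oriented analytic chart centered at $x_0$
in which $g(x_0)$ is the Euclidean metric $g_0$, and let $\om_*$ be the constant
form $\rho_*(x_0)$. On $\R^4$ use cylindrical coordinates
$(x^1,x^2,x^3,x^4)=(x^1,x^2,r,\theta)$, and put
$$
\om_0:=dx^1\wedge dx^2+r\,dr\wedge d\theta,\qquad
p:=(x^1,x^2,r),\qquad p_0:=(0,0,1).
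$$
Choose smooth compactly supported functions $k(p)$, $\chi(x^1,x^2)$ and
$\beta(r)$, with $k$ and $\beta$ supported in $r>0$, as follows.
\begin{itemize}
\item $k=-r^3/3$ near $p_0$, and $|\p_1k|\le1/2$.
\item $0\le\chi\le1$, with $\chi=1$ only at the origin, and
$\chi=1-((x^1)^2+(x^2)^2)^2$ near the origin.
\item $\beta(1)=0$ and $\beta'\le1$, with equality only at $r=1$, and
$\beta'=1-(r-1)^4$ near $r=1$.
\end{itemize}
For $0\le\eps\le1$ define
$$
\phi_\eps(p):=r-(1-\eps)\chi\beta,\qquad
\Phi_\eps(p,\theta):=(x^1,x^2,\phi_\eps(p),\theta).
$$
Then $\p_r\phi_\eps\ge\eps$, with equality at $p_0$. So $\Phi_\eps$ is a
diffeomorphism for $\eps>0$. The map $\Phi_0$ is a homeomorphism that is a
diffeomorphism off the circle $p=p_0$, and $\phi_0=1+O(|p-p_0|^5)$.

Since $\mathrm{GL}^+(4,\R)$ is connected, there is a compactly supported
isotopy of $\R^4$ from the identity to a map $\Psi$ such that
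$\Psi^*\om_*=\om_0$ on a ball containing the supports of $k$ and $\chi\beta$.
For $\eps>0$ put
$$
\sigma:=\Psi^*\om_*+d(k\,dx^2),\qquad\sigma_\eps:=(\Phi_\eps)_*\sigma .
$$
The square of $\om_0+s\,d(k\,dx^2)$ is $(1+s\p_1k)\om_0^2$. Hence $\sigma_\eps$
is symplectic, and it is joined to $\om_*$ by symplectic forms that agree with
$\om_*$ outside a fixed ball $B_R$. As $H^2_c(\R^4)=0$, inserting these forms
into $M$ does not change the cohomology class. Near the circle $p=p_0$ we have
\begin{equation}\label{eq:sigma}
\sigma=d(x^1-r^3/3)\wedge dx^2+r\,dr\wedge d\theta .
\end{equation}

\begin{proposition}[{\bf The Model Becomes Singular}]\label{prop:model}
For each $\kappa\ge1$ there is an $\eps>0$ such that the following holds. Let
$\rho_1$ be a symplectic form on $M$ that equals $\om_*$ near $x_0$ and
satisfies
\begin{equation}\label{eq:rho1}
u_1\ge1/\kappa,\qquad|\rho_1|^2\le\kappa u_1 .
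\end{equation}
Let $\rho_0$ be obtained by replacing $\rho_1$ on $B_{\ell R}$ with the form
whose Cartesian coefficients at $x$ are those of $\sigma_\eps$ at $x/\ell$. If
$\ell>0$ is sufficiently small, then $T(\rho_0)\le\eps\ell^2$ and the solution
satisfies estimates of the form~\eqref{eq:rate}.
\end{proposition}

The proof needs an estimate for degenerate parabolic systems. Fix $b,\eta>0$
and put $\Om_j:=\{p:|p-p_0|<jb\}\times S^1$. Call a function of
$z=(p,\theta)\in\overline\Om_4$, of a vector $v$, and of finitely many
derivatives of $v$ \emph{admissible} if it is a polynomial in the derivatives
of $v$ whose coefficients have the following property. They are smooth in $p$
and extend holomorphically in $(\theta,v)$, with all derivatives bounded, to
the domain $|\mathrm{Im}\,\theta|<2\eta$, $|v|<2\eta$. Here $|v|$ is the maximum
norm.

\begin{lemma}[{\bf Degenerate Parabolic Estimate}]\label{lem:degenerate}
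Let $v$ be a smooth solution on $\overline\Om_4\times[0,T]$ of
\begin{equation}\label{eq:v}
\p_tv=\sum_{a=1}^4X_aX_av+Q(z,v,\p v),\qquad v(\cdot,0)=0,\qquad|v|\le\eta .
\end{equation}
Suppose that the vector fields $X_a=X_a^i(z,v)\p_i$ and the function $Q$ are
real and admissible, that $Q$ has degree at most two in $\p v$, and that the
following conditions hold.

\pt{a} Each $\p_i$ is a combination of $X_1,\dots,X_4,\p_\theta$ whose
coefficients are admissible functions of $(z,v)$.

\pt{b} On the strip $|\mathrm{Im}\,\theta|<2\eta$, the functions $X^i_a(z,0)$
are within $c\ell$ of functions independent of $\theta$.

\pt{c} There is a continuous function $m>0$ on $\overline\Om_4\times[0,T]$,
with $m\ge T-t$ everywhere and $m\ge1/c$ outside $\Om_1$, such that
$m^2|\p F|^2\le c\sum_a|X_aF|^2$ for all functions $F$.

\pt{d} The spatial derivatives of $v$ of order at most $12$ are bounded by $c$
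outside $\Om_1$.

\smallskip\noindent
Then there are constants $t_0,\ell_0,c'>0$, depending only on $b,\eta,c$ and
the bounds for the admissible functions, such that $T\le t_0$ and
$\ell\le\ell_0$ imply
$$
\norm{v(\cdot,t)}_{W^{10,2}(\Om_3)}\le c'\sqrt t,\qquad0\le t\le T .
$$
\end{lemma}

\begin{proof}
\step{Step 1. The differentiated system.}
Let $W:=(\p^\alpha v)_{|\alpha|\le10}$ and apply $\p^\alpha$ to~\eqref{eq:v}.
Apart from $\sum_aX_aX_a\p^\alpha v$, each term on the right is an admissible
function of $(z,v)$ times a product of derivatives of $v$. The orders of these
derivatives are at most $11$ and their sum is at most $12$. So at most one
factor has order greater than six. Using (a) we obtain
\begin{equation}\label{eq:W}
\p_tW=\sum_aX_aX_aW+\sum_aB^aX_aW+B\,\p_\theta W+CW+H,
\end{equation}
where $B^a,B,C,H$ are admissible and involve at most six derivatives of $v$.
Choose cutoff functions $\psi(p)$ and $\zeta(p)$ with values in $[0,1]$. Let
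$\psi$ equal one on $\Om_1$ and have support in $\Om_2$, and let $\zeta$ equal
one on $\Om_3$ and have support in $\Om_4$. Then $\zeta W$
satisfies~\eqref{eq:W} with $H$ replaced by $\zeta H+H'$, where $H'$ vanishes
on $\Om_3$ and is bounded by (d).

\step{Step 2. The weight.}
Let $A$ and $N$ be positive numbers, to be chosen below. Let $\mu$ be the
Fourier multiplier in $\theta$ with symbol $\mu_k:=\min(|k|,N)$. Define
$$
\tau:=A(T-t)\psi(p),\qquad\Lambda:=e^{\tau\mu},\qquad
w:=\Lambda\zeta W,\qquad E:=\sum_a\norm{X_aw}^2 .
$$
Unmarked norms and inner products are those of $L^2(dp\,d\theta)$. Since $\mu$
is bounded, $w$ is smooth. No constant below depends on $N$.

For fixed $p$ and $t$ we use the norm $|\cdot|_\tau$ of the appendix. Assume
that $AT\le\eta$. By Lemma~\ref{lem:products}~(iii) we have
$|\p^\alpha v|_\tau\le c\norm{w}$ on $\Om_2$ for $|\alpha|\le6$. Hence, by
parts (i) and (ii) of that lemma, there is a constant $\delta_0>0$ such that,
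as long as $\norm{w}\le\delta_0$,
\begin{equation}\label{eq:coeff}
|X_a^i|_\tau+|\mathrm{div}X_a|_\tau+|B^a|_\tau+|B|_\tau+|C|_\tau+|H|_\tau\le c_0 .
\end{equation}
Outside $\Om_2$ this bound follows from (d), because $\tau=0$ there. The
constants $\delta_0$ and $c_0$ do not depend on $A$. We now fix $A:=c_0$. By
(b) and Lemma~\ref{lem:products}, for each $p$ and $t$ the operators on
$L^2(S^1)$ satisfy
\begin{equation}\label{eq:comm}
\norm{\Lambda^{\pm1}X^i_a\Lambda^{\mp1}-X^i_a}\le c\,\tau\,(\ell+\norm{w}).
\end{equation}

\step{Step 3. The second order term.}
Since $\Lambda^{\pm1}\p_i\Lambda^{\mp1}=\p_i\mp(\p_i\tau)\mu$, we can write
$\Lambda^{\pm1}X_a\Lambda^{\mp1}=X_a+R_a^\pm$ with
$$
R_a^\pm:=(\Lambda^{\pm1}X^i_a\Lambda^{\mp1}-X^i_a)\p_i
\mp\Lambda^{\pm1}X^i_a\Lambda^{\mp1}(\p_i\tau)\mu .
$$
By (c) we have $(T-t)\norm{\p w}\le c\sqrt E$. The derivative of $\psi$
vanishes on $\Om_1$, so (c) also gives
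$\norm{\,|\p\psi|\,\p_\theta w}\le c\sqrt E$. With~\eqref{eq:coeff}
and~\eqref{eq:comm} it follows that
$$
\norm{R_a^\pm w}\le cA(\ell+\norm{w}+T)\sqrt E .
$$
Choose $\delta_1\le\delta_0$, $\ell_0$ and $t_0\le\eta/A$ so small that
$\sum_a\norm{R^\pm_aw}^2\le E/100$ whenever $\norm{w}\le\delta_1$,
$\ell\le\ell_0$ and $T\le t_0$. Integration by parts then gives
\begin{align*}
\sum_a\inner{w}{\Lambda X_aX_a\Lambda^{-1}w}
&=-\sum_a\inner{(X_a+R_a^-)w+\Lambda^{-1}(\mathrm{div}X_a)\Lambda w}{(X_a+R_a^+)w}\\
&\le-\tfrac34E+c\norm{w}^2 .
\end{align*}

\step{Step 4. The remaining terms.}
By~\eqref{eq:coeff} and Lemma~\ref{lem:products}~(i), the terms with $B^a$,
$C$, $H$ and $H'$ contribute at most $\frac14E+c(1+\norm{w}^2)$ to
$\inner{w}{\p_tw}$. The term with $B$ and the time derivative of $\Lambda$
together contribute at most
$$
A\int\sum_k(1+|k|-\psi\mu_k)|\hat w_k|^2\,dp
\le A\int\sum_k\Bigl(1+(1-\psi)|k|+\frac{k^2}N\Bigr)|\hat w_k|^2\,dp .
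$$
Since $1-\psi$ vanishes on $\Om_1$, condition (c) bounds this by
$$
c\norm{w}^2+c\norm{w}\sqrt E+\frac{c\,E}{N(\min m)^2}.
$$
Choose $N$ so large that the last term is at most $E/8$. This is the only
place where the minimum of $m$ enters. Adding the estimates, we find
$$
\frac d{dt}\norm{w}^2\le c\,(1+\norm{w}^2)\qquad
\text{as long as }\norm{w}\le\delta_1 .
$$
As $w$ vanishes at $t=0$, we conclude after shrinking $t_0$ that
$\norm{w}^2\le ct<\delta_1^2$ on $[0,T]$. Finally
$\norm{\zeta W}\le\norm{w}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
Apply the first scaling in~\eqref{eq:scaling} with $q=\ell^{-2}$ and use the
coordinates $x/\ell$. In the chart the metric now has the Cartesian
coefficients $g(\ell x)$, and $\rho_0$ equals $\sigma_\eps$ on $B_R$. We must
show that $T(\rho_0)\le\eps$. For small $\ell$ the metric extends
holomorphically to any given bounded subset of $\mathbb C^4$, where it equals
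$g_0+O(\ell)$. Constants in this proof are independent of $\eps$, $\ell$ and
$\rho_1$, provided that $\ell$ is small in terms of $\rho_1$.

\step{Step 1. New coordinates.}
Let $\hat y$ be a compactly supported smooth function on $\R^4$ that equals $r$
near the circle $p=p_0$. Choose $b$ so small that $\hat y=r$
and~\eqref{eq:sigma} hold on a neighborhood of $\overline\Om_4$. Let $y$ be the
solution on $M\times[0,T(\rho_0))$ of the linear equation
$$
\cP y=0,\qquad y_0=\hat y\circ\Phi_\eps^{-1}.
$$
We use $y$ as a coordinate in place of $r$. Accordingly we write the points of
$\Om_4$ as $z=(x^1,x^2,y,\theta)$. By the implicit function theorem there is,
for small $t$, a smooth function $\phi$ on $\overline\Om_4$ with initial value
$\phi_\eps$ such that
$$
F_t(z):=(x^1,x^2,\phi(z,t),\theta)\qquad\text{satisfies}\qquad y_t(F_t(z))=y .
$$
Since $(\p_ry_t)\,\phi_y=1$, we have $\phi_y>0$ and $F_t$ is an embedding. The
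function $\phi$ can be continued past any time $t<T(\rho_0)$ up to which
$\p_t\phi$ is bounded in $C^1$, because $\p_ry_t$ then stays bounded away from
zero on the image of $F_t$.

Put $x^5:=y$ and $P^{\alpha\beta}:=\{x^\alpha,x^\beta\}$ for
$1\le\alpha,\beta\le5$, and regard
$$
U:=(\phi,(P^{\alpha\beta}))
$$
as a function of $(z,t)$. The indices $i,j$ run over $\{1,2,4,5\}$, and
$\p_i,\p_t$ now refer to the coordinates $(z,t)$. With
$D^\alpha:=\{x^\alpha,\cdot\}$ we have
\begin{gather*}
D^\alpha=P^{\alpha i}\p_i,\qquad\{F,G\}=P^{ij}\p_iF\,\p_jG,\qquad
\gamma^{\alpha\beta}=g_{ab}P^{a\alpha}P^{b\beta},\\
\cP=\p_t-\gamma^{ij}\p_i\p_j+\sum_{i\ne5}\Gamma^i\p_i .
\end{gather*}
The last formula uses~\eqref{eq:Px} and $\cP y=0$. The metric and its
Christoffel symbols are evaluated at $F_t(z)$, so $\Gamma^a$ and $n_e$ are
functions of $(z,U)$. Equation~\eqref{eq:Px} for $x^3=\phi$ reads
\begin{equation}\label{eq:phi}
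\p_t\phi=\gamma^{ij}\p_i\p_j\phi-\sum_{i\ne5}\Gamma^i\p_i\phi+\Gamma^3 .
\end{equation}
In~\eqref{eq:bracket} with $F=x^\alpha$ and $G=x^\beta$ we have
$D^bF=P^{b\alpha}$ and $D^bG=P^{b\beta}$. So the right hand side involves only
$U$ and its first derivatives, and has degree at most two in the latter.
Altogether
\begin{equation}\label{eq:U}
\p_tU=\gamma^{ij}\p_i\p_jU+Q_0(z,U,\p U).
\end{equation}
No negative power of $\phi_y$ occurs in this system.

Define $X_a:=(g^{1/2})_{ab}D^b$, so that $\gamma=\sum_aX_a\otimes X_a$, and put
$v:=U-U(\cdot,0)$. Then~\eqref{eq:U} takes the form~\eqref{eq:v}. The initial
value of $U$ is independent of $\theta$ and $\ell$ and is smooth in
$\eps\in[0,1]$. By~\eqref{eq:sigma}, at $t=0$,
\begin{equation}\label{eq:frame}
D^1=\p_2+y\p_\theta,\quad D^2=-\p_1,\quad
D^4=-y\p_1-y^{-1}\p_y,\quad D^5=y^{-1}\p_\theta .
\end{equation}
Hence $D^1,D^2,D^4,D^5$ and $D^1,D^2,D^4,\p_\theta$ are frames with bounded
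inverses for all small complex $v$. For small $\eta$ it follows that $X_a$ and
$Q$ are admissible, uniformly in $\eps$ and $\ell$, and that conditions (a)
and (b) of Lemma~\ref{lem:degenerate} hold. Since $D^3=(\p_i\phi)D^i$, we also
have, when $v$ is small in $C^1$,
\begin{equation}\label{eq:elliptic}
\phi_y^2\,|\p F|^2\le c\sum_a|X_aF|^2 .
\end{equation}

\step{Step 2. The function $\phi_y$ decreases.}
Differentiating~\eqref{eq:phi} expresses $\p_t\phi_y$ as a continuous function
of $z$, $\eps$, $\ell$ and the $3$-jet of $v$. We evaluate this function at
$\eps=\ell=0$ and $v=0$. There $\phi=1+O(|p-p_0|^5)$, the metric is Euclidean,
and $\Gamma^3=-\phi\gamma^{44}$. By~\eqref{eq:frame},
$$
\gamma^{44}=(P^{14})^2+(P^{24})^2+(P^{34})^2=y^2+O(|p-p_0|^8).
$$
So the right hand side of~\eqref{eq:phi} is $-y^2+O(|p-p_0|^3)$, and its
$y$-derivative at $p_0$ equals $-2$. We can therefore fix first $b$ and then
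$\eta$ such that, for small $\eps$ and $\ell$, the bound
\begin{equation}\label{eq:B1}
\norm{v(\cdot,t)}_{C^3(\overline\Om_4)}\le\eta
\end{equation}
implies
\begin{equation}\label{eq:decay}
-c\le\p_t\phi_y\le-1\quad\text{on }\overline\Om_4,\qquad
\phi_y\ge1/c\quad\text{outside }\Om_{1/4}.
\end{equation}
Outside the solid torus we consider the bound
\begin{equation}\label{eq:B2}
\sum_{k=0}^3\Bigl(\frac{|\nabla^k(\pi_t-\pi_0)|}{|\pi_0|}
+|\nabla^k(y_t-y_0)|\Bigr)\le\eta\qquad\text{on }M\setminus\Phi_\eps(\Om_1).
\end{equation}
On this set $|\pi_0|\le c$, and $\pi_0/|\pi_0|$ is uniformly nondegenerate.
This follows from~\eqref{eq:rho1} and the smoothness of $\Phi_0^{-1}$ off the
circle. We take $\eta$ so small that~\eqref{eq:B2} keeps $\pi_t/|\pi_0|$
uniformly nondegenerate. Up to any fixed order, the derivatives of $y_0$ on
this set are bounded by $c$ and those of $\pi_0$ by $c|\pi_0|$.

In Steps 3 and 4 we assume that $T<T(\rho_0)$, that $T\le t_0$ for a small
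constant $t_0$, and that $\phi$ exists and~\eqref{eq:B1} and~\eqref{eq:B2} hold
on $[0,T]$.

\step{Step 3. Estimates away from the circle.}
By~\eqref{eq:elliptic} and~\eqref{eq:decay} the system~\eqref{eq:U} is
uniformly parabolic outside $\Om_{1/4}$. By~\eqref{eq:B1} and the equation,
$\gamma^{ij}$ and $Q_0$ are Lipschitz functions of $(z,t)$. Repeated use of the
local Schauder estimates up to the initial time bounds the spatial derivatives
of $U$, to any fixed order, on $\overline\Om_3\setminus\Om_{1/2}$.

The same argument applies to the system formed by~\eqref{eq:pi} and $\cP y=0$
near a point $x\in M\setminus\Phi_\eps(\Om_2)$, once we have applied the second
scaling in~\eqref{eq:scaling} with $q=|\pi_0(x)|$. This scaling makes the system
uniformly parabolic and multiplies the time interval by $q^2\le c$. So on
$M\setminus\Phi_\eps(\Om_2)$ the spatial derivatives of $y$ are bounded by $c$
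and those of $\pi$ by $c|\pi_0|$, to any fixed order.

We have $|\phi-\phi_\eps|\le ct$ and $\phi_y>0$. Hence, if $t_0$ is small,
$$
\Phi_\eps(\Om_2\setminus\Om_1)\subset F_t(\Om_3\setminus\Om_{1/2}),\qquad
F_t(\overline\Om_4\setminus\Om_3)\subset M\setminus\Phi_\eps(\Om_2),
$$
and $\Phi_\eps(\Om_1)\subset F_t(\Om_4)$. On the two collars $\phi_y$ is bounded
above and below. There $\phi$ and $y$ are inverse functions in the third
variable, and $P$ is determined by $\pi$ and $dy$. So the derivative bounds
pass from each coordinate system to the other. They therefore hold on all of
$\overline\Om_4\setminus\Om_1$ and of $M\setminus\Phi_\eps(\Om_1)$. The
equations now bound the time derivatives. It follows that the left hand side
of~\eqref{eq:B2} and the $C^3$-norm of $v$ outside $\Om_1$ are at most $ct$.

\step{Step 4. Estimates near the circle.}
By~\eqref{eq:decay},
$$
\phi_y(z,t)\ge\phi_y(z,T)+T-t>T-t .
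$$
Together with~\eqref{eq:elliptic} and~\eqref{eq:decay}, this is condition (c)
of Lemma~\ref{lem:degenerate} with $m=\phi_y$. Condition (d) was proved in
Step~3. The lemma and the Sobolev embedding theorem give
$\norm{v(\cdot,t)}_{C^3(\Om_3)}\le c\sqrt t$.

\step{Step 5. Conclusion.}
If the constant $t_0$ is small, Steps 3 and 4 give~\eqref{eq:B1}
and~\eqref{eq:B2} with $\eta/2$ in place of $\eta$. By continuity and Step~1,
$\phi$ exists and both bounds hold for all $t<\min(t_0,T(\rho_0))$. Since $t_0$
is independent of $\eps$, we may fix $\eps<t_0$. By~\eqref{eq:decay},
$$
0<\phi_y(p_0,\theta,t)\le\eps-t
$$
for all these $t$. Hence $T_*:=T(\rho_0)\le\eps$.

The function $t\mapsto\min\phi_y$ is decreasing. If its limit at $T_*$ were
positive, then~\eqref{eq:B1} and~\eqref{eq:B2} would keep $\rho_t$ bounded in
$C^1$ and uniformly nondegenerate, in contradiction to
Theorem~\ref{thm:semiflow}~(ii). So the limit is zero, and~\eqref{eq:decay}
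gives
$$
T_*-t\le\min\phi_y\le c\,(T_*-t).
$$
On $F_t(\Om_4)$ the Pfaffian of $(\pi^{ab})$ is, up to sign, $\phi_y$ times that
of $(P^{ij})$. So $u$ is comparable to $1/\phi_y$ there. Elsewhere $u$ is
bounded in terms of $\rho_1$, by~\eqref{eq:B2}. Finally $|\rho^+/u|\le|\pi|$ is
bounded by~\eqref{eq:B1} and~\eqref{eq:B2}. This gives~\eqref{eq:rate}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:singular}]\label{proof:singular}
Near $x_0$ write $\rho_*-\om_*=d\alpha$ with $\alpha=O(|x|^2)$. Subtract from
$\rho_*$ the differential of $\alpha$ cut off at the scale $s$. The result
equals $\om_*$ near $x_0$. The change is supported in $B_s$ and is $O(s)$ in
$C^0$ and $O(1)$ in $C^1$, so it tends to zero in $W^{1,4}$. The constant
$\kappa$ in~\eqref{eq:rho1} can be chosen independently of $s$. By a diagonal
argument we may therefore assume that $\rho_*=\om_*$ near $x_0$.

Apply Proposition~\ref{prop:model} with $\rho_1=\rho_*$ and let $\ell\to0$. As
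$\eps$ is fixed, the forms $\rho_0$ have values in a fixed compact set of
nondegenerate forms, and
$\norm{\rho_0-\rho_*}_{W^{1,p}}=O(\ell^{4/p-1})$. This gives the second
sequence in (iii).

To construct the first, fix a small $q\in(0,1)$ and a small radius $s$. Choose
a smooth nondecreasing function $f_1:\R\to[q,1]$ that equals $q$ on
$(-\infty,-2]$ and one on $[-1,\infty)$. For $L\ge1$ put
$f(\xi):=f_1((\xi-\log s)/L)$. With $\alpha_*:=\frac12\iota(x)\om_*$ define
$$
\rho':=d\bigl(f(\log|x|)\,\alpha_*\bigr)\quad\text{on }B_s,\qquad
\rho':=\rho_*\quad\text{elsewhere}.
$$
On $B_s$ the square of $\rho'$ is $(f^2+\frac12ff')\om_*^2$. So $\rho'$ is
symplectic, and interpolating linearly between $f$ and $1$ joins it to
$\rho_*$ in $\sS_a$. On $B_s$ we also have $|\rho'-f\om_*|\le c|f'|$ and
$|\p\rho'|\le c(|f'|+|f''|)/|x|$, and hence
$$
\int_{B_s}|\p\rho'|^4\le c\int_\R(|f'|+|f''|)^4\,d\xi\le c(q)L^{-3}.
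$$
Thus $\rho'$ is as close to $\rho_*$ in $W^{1,4}$ as we wish when $s$ is small
and $L$ is large. For large $L$ the form $\rho_1:=\rho'/q$ equals $\om_*$ near
$x_0$ and satisfies~\eqref{eq:rho1} with a constant $\kappa$ that does not
depend on $q$, $s$ or $L$. So Proposition~\ref{prop:model} provides a form
$\rho_0$, with $\eps$ independent of these parameters. By~\eqref{eq:scaling}
the form $q\rho_0\in\sS_a$ has maximal existence time at most $q^2\eps\ell^2$.
Since the $L^4$-norm of the derivative is invariant under dilations,
$$
\norm{q\rho_0-\rho'}_{W^{1,4}}\le cq .
$$
Let $q$ and $s$ tend to zero, choosing $L$ large and then $\ell$ small at each
stage. This gives the first sequence in (iii).

Both sequences satisfy (ii), after passing to a subsequence. In both cases the
forms agree with $\rho_*$ outside balls that shrink to $x_0$, and the energy
density $|\rho^+|^2/u$ is uniformly bounded. Hence the energies converge, and
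(i) holds as well.
\end{proof}

\appendix
\section{Products with Exponential Weights}\label{app:products}

Let $\tau\ge0$ and $N>0$. Put $\mu_k:=\min(|k|,N)$, and let $\Lambda$ be the
multiplier on $L^2(S^1)$ with symbol $e^{\tau\mu_k}$. We give $S^1$ measure one
and define
$$
|F|_\tau:=\sum_{k\in\mathbb Z}(1+|k|)\,e^{\tau\mu_k}|\hat F_k| .
$$

\begin{lemma}[{\bf Products and Compositions}]\label{lem:products}
The following hold, with constants independent of $N$.

\pt{i} We have $|FG|_\tau\le|F|_\tau|G|_\tau$. As operators on $L^2(S^1)$,
$$
\norm{\Lambda^{\pm1}F\Lambda^{\mp1}}\le|F|_\tau,\qquad
\norm{\Lambda^{\pm1}F\Lambda^{\mp1}-F}\le\tau\,|F-F_0|_\tau
$$
for every constant $F_0$. Moreover
$$
|\inner{w}{\Lambda F\Lambda^{-1}\p_\theta w}|
\le|F|_\tau\sum_k(1+|k|)|\hat w_k|^2 .
$$
\pt{ii} Let $F(\theta,v)$ be holomorphic and bounded by one for
$|\mathrm{Im}\,\theta|<2\eta$ and $|v|<2\eta$. If $\tau\le\eta$ and each
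component of $v=v(\theta)$ has norm $|\cdot|_\tau$ at most $\eta$, then
$$
|F(\cdot,0)|_\tau\le c,\qquad|F(\cdot,v)-F(\cdot,0)|_\tau\le c\,|v|_\tau .
$$
\pt{iii} Let $B\subset\R^3$ be a ball and let $\tau=\tau(p)\ge0$ be bounded in
$C^2(B)$. Then
$$
\sup_{p\in B}|F(p,\cdot)|_{\tau(p)}\le
c\sum_{|\alpha|\le4}\norm{\Lambda\p^\alpha F}_{L^2(B\times S^1)} .
$$
\end{lemma}

\begin{proof}
Since $|\mu_k-\mu_{k-l}|\le\mu_l\le|l|$, we have
$$
e^{\pm\tau(\mu_k-\mu_{k-l})}\le e^{\tau\mu_l},\qquad
|e^{\pm\tau(\mu_k-\mu_{k-l})}-1|\le\tau|l|e^{\tau\mu_l}.
$$
Also $1+|k|\le(1+|l|)(1+|k-l|)$ and
$|k-l|^2\le(1+|k-l|)(1+|k|)(1+|l|)$. Part (i) follows from these inequalities
and Young's inequality for convolutions.

For (ii) expand $F=\sum_\alpha F_\alpha(\theta)v^\alpha$. By Cauchy's estimates
the $k$th Fourier coefficient of $F_\alpha$ is at most
$(2\eta)^{-|\alpha|}e^{-2\eta|k|}$. Hence
$|F_\alpha|_\tau\le c(2\eta)^{-|\alpha|}$, and the series converges by (i).

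For (iii) put $G_k(p):=e^{\tau(p)\mu_k}\hat F_k(p)$. The embedding
$W^{2,2}(B)\subset C^0(B)$ and the Cauchy--Schwarz inequality give
$$
\sum_k(1+|k|)\sup_B|G_k|\le
c\Bigl(\sum_k(1+|k|)^4\norm{G_k}^2_{W^{2,2}(B)}\Bigr)^{1/2}.
$$
Each derivative that falls on $e^{\tau\mu_k}$ contributes a factor of at most
$c(1+|k|)$. The assertion now follows from Parseval's identity.
\end{proof}

\end{document}
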